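# Cost is monotone under weak containment, and differs from pseudocost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cost is monotone under weak containment for every countable group. This removes the finiteness hypotheses from theorems of Kechris, Abért–Weiss and Tucker-Drob. It follows that the Bernoulli shift always has maximal cost and that the generic action always has minimal cost. We also construct a locally free group that has a treeable free action of cost 2, while its Bernoulli shift has pseudocost 2 and infinite cost. Thus pseudocost can differ from cost, and a treeable group need not be strongly treeable.

## 1. Introduction

All groups are countable, and all actions preserve a probability measure on a standard Borel space. We write $\alpha\prec\beta$ for weak containment and $s_G$ for the Bernoulli shift of $G$ on $[0,1]^G$. The cost of an action is $C(\alpha)$, and $C(G)$ is the infimum of the costs of the free actions of $G$.

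### Previous results

Tucker-Drob's paper [TD] has two main parts.

The first shows that a group with the unique trace property is *shift-minimal*: every nontrivial action weakly contained in $s_G$ is free. This implication has since become an equivalence. By Bader–Duchesne–Lécureux [BDL] and Breuillard–Kalantar–Kennedy–Ozawa [BKKO], both properties are equivalent to triviality of the amenable radical.

The second part, which we improve here, is the monotonicity theorem behind the results of [TD] on fixed price 1. For finitely generated groups, Kechris [Ke, Corollary 10.14] proved that $\alpha\prec\beta$ implies $C(\beta)\le C(\alpha)$ for free actions. Abért and Weiss [AW] extended this to groupoid cost. They also proved that $s_G$ is weakly contained in every free action of an infinite group $G$, so $s_G$ has maximal cost when $G$ is finitely generated.

To treat arbitrary groups, Tucker-Drob introduced the *pseudocost*
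$$PC(E)=\inf\Big\{\liminf_n C(E_n): E_0\subseteq E_1\subseteq\cdots,\ \bigcup_nE_n=E\Big\}\le C(E).$$
He proved the following [TD, Theorem 1.5 and Corollary 6.8].

* **(T1)** If $\alpha$ is free and $\alpha\prec\beta$, then $PC(\beta)\le PC(\alpha)$.
* **(T2)** $PC(E)=C(E)$ if $C(E)<\infty$, if $E$ is treeable, or if $PC(E)=1$.

This gives $C(\beta)\le C(\alpha)$ provided that $C(\beta)<\infty$, or $\beta$ is treeable, or $C(\alpha)=1$ [TD, Theorem 1.6]. It also shows that the generic cost is either $C(G)$ or $\infty$ [TD, Theorem 1.10]. To my knowledge these are still the best results for general groups; see the survey [BK, §7]. Three questions are left open in [TD, §7.2]:

1. Can $PC(E)<C(E)$?
2. If some free action of $G$ has infinite cost, must $s_G$ have infinite cost?
3. If some free action of $G$ has finite cost, must $s_G$ have finite cost?

In October 2026, OpenAI [OAI] announced a finitely generated group of cost 1 whose Bernoulli shift has cost greater than 1; see the accounts in [DS, PW]. That group is nonamenable of cost 1, hence not treeable. By (T2), pseudocost equals cost for all its actions.

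### New results

**Theorem A.** *Let $G$ be any countable group, and let $\alpha\prec\beta$ be free actions of $G$. Then $C(\beta)\le C(\alpha)$. The same holds for non-free actions if $C$ denotes groupoid cost.*

**Corollary B.** *Let $G$ be a countably infinite group.*

1. *The shift $s_G$ has maximal cost among free actions. In particular, $G$ has fixed price if and only if $C(s_G)=C(G)$.*
2. *If $G$ has the unique trace property, then every nontrivial action weakly contained in $s_G$ is free and has this maximal cost.*
3. *The generic action of $G$ on a nonatomic standard probability space has cost $C(G)$.*

Part 1 answers Question 2 positively. Part 3 solves Problem 10.11 of [Ke].

Theorem A would follow from (T1) if pseudocost always equalled cost. It does not.

**Theorem C.** *Let $w(a,b)=ab\,ab^2\,ab^3\cdots ab^{360}$ and*
$$\Gamma=\langle\, b,a_0,a_1,a_2,\dots \mid a_{n-1}=w(a_n,b)\ \ (n\ge1)\,\rangle .$$
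*Then $\Gamma$ is an increasing union of free groups of rank 2, and:*

1. *$C(s_\Gamma)=\infty$.*
2. *$\Gamma$ has a free treeable action of cost 2. This action can be chosen ergodic and orbit equivalent to a free action of $\mathbb F_2$.*
3. *Every free action of $\Gamma$ has pseudocost 2.*
4. *$s_\Gamma$ is not treeable.*

So the answer to Question 1 is yes, and the answer to Question 3 is no. Parts 2 and 4 answer negatively Gaboriau's question [Ga] whether a group with one treeable free action has only treeable free actions. The theorem also shows that fixed price is not preserved by orbit equivalence of groups, even among groups orbit equivalent to $\mathbb F_2$.

### Sources of the methods

Lemma 1 is a relative version of Kechris's semicontinuity argument, as extended in [TD, Theorem 6.4]. The new ingredient in Theorem A is the finiteness criterion in Lemma 2.

Theorem C uses a strategy that I credit to [OAI], which I know only in outline. A height function makes one action cheap, while a rank bound for presentations built from random permutations makes the Bernoulli shift expensive. Height functions are also used to cut edges in [PW], and a related lower bound for subgraphings appears in [BGV]. No result of these three preprints is used below. Here we need a rank bound that is uniform along an infinite tower of groups, and an exact treeing of the union.

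The proof of the rank bound adapts the minimal-graph method of Arzhantseva–Ol'shanskii [AO], with a complexity in the spirit of McCammond–Wise's perimeter [MW].

## 2. Monotonicity of cost

Groups act on the right, and null sets are ignored. The Bernoulli shift is given by $(xg)(h)=x(gh)$. Finite sets carry the uniform probability measure.

Let $\alpha$ be an action of $G$ on $(X,\mu)$. View $(x,g)\in X\times G$ as an *arrow* from $x$ to $xg$, with product $(x,g)(xg,h)=(x,gh)$. Let $m$ be the product of $\mu$ and counting measure. For a measurable set $\Phi$ of arrows, let $\langle\Phi\rangle$ consist of the identity arrows and all finite products of arrows of $\Phi$ and their inverses. Put
$$C(\alpha)=\inf\{m(\Phi):\langle\Phi\rangle=X\times G\}.$$
This is the groupoid cost. For free actions it is the usual cost.

We use the following standard form of weak containment [BK, §2.2]. Let $\beta$ be an action on $(Y,\nu)$. Then $\alpha\prec\beta$ if and only if, for every finite set $A$, every measurable $\xi:X\to A$ and every finite $W\subseteq G$, the law of $(\xi(xg))_{g\in W}$ is a limit of laws of $(\zeta(yg))_{g\in W}$ with $\zeta:Y\to A$ measurable.

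For finite sets $F,S\subseteq G$, define the relative cost
$$\rho_\alpha(S\mid F)=\inf\{m(\Phi): X\times S\subseteq\langle\Phi\cup(X\times F)\rangle\}\le |S|.$$
The arrows of $\Phi$ may use any elements of $G$.

**Lemma 1.** *Suppose $\rho_\alpha(S\mid F)<r$. Then there are a finite set $A$, a finite set $W\subseteq G$ containing $F\cup S$, and a function $\theta:A^W\to[0,\infty)$ such that the functional*
$$I(\zeta)=\int\theta\big((\zeta(yg))_{g\in W}\big)\,d\nu(y)$$
*has the following properties.*

1. *For the action $\alpha$, some $\xi:X\to A$ satisfies $I(\xi)<r$.*
2. *If $\beta$ is an action on $(Y,\nu)$ of any subgroup of $G$ containing $W$, then $\rho_\beta(S\mid F)\le I(\zeta)$ for every measurable $\zeta:Y\to A$.*

*In particular, $\alpha\prec\beta$ implies $\rho_\beta(S\mid F)\le\rho_\alpha(S\mid F)$.*

*Proof.* For a set $\Psi$ of arrows of an action on $Y$, let $M_\ell(\Psi)$ be the set of arrows in $Y\times S$ that are not products of at most $\ell$ arrows from $\Psi\cup(Y\times F)$ and their inverses.

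Choose $\Phi$ witnessing $\rho_\alpha(S\mid F)<r$, and put $\Phi_Q=\Phi\cap(X\times Q)$. As the finite set $Q$ increases to $G$ and $\ell\to\infty$, the sets $M_\ell(\Phi_Q)$ decrease to a null set. They lie in $X\times S$, which has finite measure. So we can fix $\ell\ge1$ and a finite symmetric $Q\supseteq F\cup S\cup\{1\}$ with
$$m(\Phi_Q)+m(M_\ell(\Phi_Q))<r.$$

Let $A$ be the power set of $Q$, and let $W$ be the set of products of $\ell$ elements of $Q$. A map $\zeta:Y\to A$ encodes the set $\Psi=\{(y,g):g\in\zeta(y)\}$. An arrow $(y,s)\in Y\times S$ lies outside $M_\ell(\Psi)$ exactly when there is a factorization $s=q_1\cdots q_k$, with $k\le\ell$ and $q_i\in Q$, such that for each $i$
$$q_i\in F\cup F^{-1},\quad\text{or}\quad q_i\in\zeta(yq_1\cdots q_{i-1}),\quad\text{or}\quad q_i^{-1}\in\zeta(yq_1\cdots q_i).$$
Hence
$$|\zeta(y)|+\#\{s\in S:(y,s)\in M_\ell(\Psi)\}$$
is a function $\theta$ of $(\zeta(yg))_{g\in W}$, and $\theta$ does not depend on the action.

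With this choice, $I(\zeta)=m(\Psi)+m(M_\ell(\Psi))$. Part 1 follows by encoding $\Phi_Q$. Part 2 holds because $\Psi\cup M_\ell(\Psi)$ is a candidate in the definition of $\rho_\beta(S\mid F)$. ∎

Define
$$p(\alpha)=\sup_S\rho_\alpha(S\mid\emptyset),\qquad \tau(\alpha)=\inf_F\ \sup_S\ \rho_\alpha(S\mid F),$$
where $F$ and $S$ range over the finite subsets of $G$.

**Lemma 2.** *$C(\alpha)<\infty$ if and only if $\tau(\alpha)=0$. In that case $C(\alpha)=p(\alpha)$.*

*Proof.* Clearly $p(\alpha)\le C(\alpha)$. Suppose that $\Phi$ generates $X\times G$ and $m(\Phi)<\infty$. For every $S$,
$$\rho_\alpha(S\mid F)\le m\big(\Phi\setminus(X\times F)\big).$$
The right side tends to $0$ as $F$ increases to $G$. Thus $\tau(\alpha)=0$.

Conversely, suppose $\tau(\alpha)=0$ and let $\varepsilon>0$. The quantity $\sup_S\rho_\alpha(S\mid F)$ is nonincreasing in $F$. So there are finite sets $F_1\subseteq F_2\subseteq\cdots$ with union $G$ such that
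$$\sup_S\rho_\alpha(S\mid F_k)<2^{-k}\varepsilon .$$
Taking $S=F_{k+1}$, choose $\Phi_k$ with
$$m(\Phi_k)<2^{-k}\varepsilon,\qquad X\times F_{k+1}\subseteq\langle\Phi_k\cup(X\times F_k)\rangle .$$
Also choose $\Phi_0$ with $X\times F_1\subseteq\langle\Phi_0\rangle$ and $m(\Phi_0)<\rho_\alpha(F_1\mid\emptyset)+\varepsilon$.

By induction, $\bigcup_{k\ge0}\Phi_k$ generates every $X\times F_k$. Therefore
$$C(\alpha)\le\rho_\alpha(F_1\mid\emptyset)+2\varepsilon\le\min\{|F_1|,\,p(\alpha)\}+2\varepsilon .$$
So $C(\alpha)$ is finite, and letting $\varepsilon\to0$ gives $C(\alpha)\le p(\alpha)$. ∎

**Proof of Theorem A.** We may assume $C(\alpha)<\infty$. Lemmas 1 and 2 give $\tau(\beta)\le\tau(\alpha)=0$, and then
$$C(\beta)=p(\beta)\le p(\alpha)=C(\alpha).\qquad∎$$

**Proof of Corollary B.** Part 1 follows because $s_G$ is weakly contained in every free action [AW].

In part 2, the action is free by [TD, Theorem 1.2]. It is therefore weakly equivalent to $s_G$, and Theorem A applies in both directions.

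For part 3, the generic action is free and weakly contains every action of $G$ [Ke, Proposition 10.1, Theorems 10.7 and 10.8]. By Theorem A, its cost is at most that of every free action. ∎

## 3. A rank bound for expanding presentations

In this section a *letter* is an element of the generating alphabet. Occurrences of $z$ and of $z^{-1}$ both count as occurrences of the letter $z$.

**Proposition 3.** *Let $K\ge1$ be an integer. Let $D=\langle\mathcal A\mid\mathcal R\rangle$ be a finite presentation whose relators have length 360 or 361. Assume:*

* **(R1)** *No letter occurs twice in a relator.*
* **(R2)** *Two distinct relators have at most one letter in common.*
* **(R3)** *For $j\le K$, any $j$ distinct relators together contain at least $30j$ letters.*

*Then a subgroup $H\le D$ generated by at most $K$ elements contains the images of at most $2K$ letters.*

*Proof.* We use Greendlinger's lemma [LS, Theorem V.4.4]. It says that if a symmetrized set of relators satisfies $C'(\lambda)$ with $\lambda\le1/6$, then every nonempty reduced word representing $1$ contains a subword of some relator $r$ of length greater than $(1-3\lambda)|r|$. By (R1) and (R2), pieces have length at most 1, so we can take $\lambda=1/359$. This gives:

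> **(G)** Every nonempty reduced word representing $1$ in $D$ contains $|r|-3$ consecutive letters of a cyclic permutation of $r^{\pm1}$, for some $r\in\mathcal R$.

**Complexes.** A *complex* $Z$ consists of a finite connected graph with a base vertex, whose edges are oriented and labelled by letters, together with a finite set of *cells*. A cell is a pair consisting of a relator and a closed edge path reading that relator. We attach a disc along each cell. The labels define a homomorphism $\pi_1(Z)\to D$. By (R1), a cell never traverses an edge twice.

Let $e(Z)$ and $f(Z)$ be the numbers of edges and cells. Call $Z$ *admissible* if:

* $\pi_1(Z)$ is generated by at most $K$ elements and has image $H$ in $D$;
* $f(Z)\le K$;
* distinct cells with the same relator have no edge in common.

A wedge of loops spelling generators of $H$, with no cells, is admissible. Define the *energy*
$$\mathcal E(Z)=e(Z)-5f(Z).$$

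Let $Z$ be admissible. By (R3) and Hall's marriage theorem, we can allot to each relator used in $Z$ thirty of its letters, with no letter allotted twice. Each cell then has thirty edges carrying the letters allotted to its relator. These sets of edges are disjoint for distinct cells. Thus
$$\text{at least }30f(Z)\text{ edges lie on cells.}\tag{1}$$
In particular $\mathcal E(Z)\ge0$.

Let $b_1$ be the first Betti number of the graph of $Z$. The group $H_1(Z)$ is a quotient of $\mathbb Z^{b_1}$ by $f(Z)$ relations, and it is generated by $K$ elements. Hence
$$b_1\le K+f(Z)\le2K.\tag{2}$$

**Step 1: there is a folded admissible complex of minimal energy.** *Folded* means that from each vertex there is at most one edge reading any given element of $\mathcal A^{\pm1}$.

Let $Z$ be admissible of minimal energy. Apply Stallings folds [St] to its graph until it is folded. Take as cells the images of the old cells, identifying duplicates, and call the result $Z'$.

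Folds are surjective on fundamental groups. So $\pi_1(Z)\to\pi_1(Z')$ is onto, and it is compatible with the maps to $D$. In a folded complex, two cells with the same relator and a common edge coincide, by (R1). Hence $Z'$ is admissible.

The two complexes use the same relators. Allot five letters to each of these relators, disjointly as above. Call an edge *reserved* if it lies on a cell whose relator was allotted the label of that edge. In each of the two complexes, the energy is exactly the number of unreserved edges. The map $Z\to Z'$ is onto on edges and sends reserved edges to reserved edges. So every unreserved edge of $Z'$ is the image of an unreserved edge, and $\mathcal E(Z')\le\mathcal E(Z)$.

From now on, $Z$ is folded and has minimal energy among all admissible complexes.

**Step 2: $f(Z)<K$.** Suppose $f(Z)=K$. No vertex other than the base vertex has degree 1, since its edge would lie on no cell and could be deleted.

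Mark the base vertex and all vertices of degree at least 3. Suppose there are $n$ marked vertices, cutting the graph into $q$ arcs. Then $b_1=q-n+1$ and $2q\ge3(n-1)+1$. By (2),
$$q\le3b_1-1<6K.$$

A cell that uses one edge of an arc uses the whole arc. By (1), some arc lying on a cell therefore has at least 6 edges. The labels of these edges are distinct. By (R2) and admissibility, the arc lies on only one cell, and that cell traverses it once.

Remove this cell and the interior of the arc. This is a collapse, so it preserves the fundamental group and admissibility. It changes the energy by at most $-6+5<0$, a contradiction.

**Step 3: long pieces of relators close up.** Let $st$ be a cyclic permutation of $r^{\pm1}$, where $r\in\mathcal R$ and $|t|=4$. Let $P$ be a path in $Z$ reading $s$. We claim that $Z$ has a path reading $t$ from the end of $P$ to its start.

Suppose that $P$ shares an edge with a cell whose relator is $r$. By (R1) and foldedness, $P$ runs along the boundary of that cell. The rest of the boundary is the required path.

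Otherwise, attach a new path of four edges reading $t$ from the end of $P$ to its start, and attach an $r$-cell along the resulting closed path. The new complex collapses onto $Z$. It has at most $K$ cells by Step 2, and the new cell shares no edge with another $r$-cell. So it is admissible. Its energy is $\mathcal E(Z)+4-5$, contradicting minimality. This proves the claim.

**Step 4: conclusion.** Let $z$ be a letter whose image lies in $H$. Take a shortest closed path at the base vertex whose label $y$ represents $z$ in $D$. Since $Z$ is folded, $y$ is a reduced word.

Suppose that $y\ne z$ as words, and apply (G) to the free reduction of $yz^{-1}$. Discarding the last letter if necessary, we find that $y$ contains $|r|-4$ consecutive letters of a cyclic permutation of some $r^{\pm1}$. By Step 3, this subpath can be replaced by a path of length 4 with the same endpoints and the same value in $D$. This contradicts the choice of a shortest path.

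Hence $z$ labels a loop edge at the base vertex. By (2), there are at most $2K$ such edges. ∎

## 4. The Bernoulli shift of $\Gamma$ has infinite cost

Put $L=360$. In the free group $\mathbb F_2=\langle a,b\rangle$, define
$$u_1=1,\qquad u_{i+1}=u_i\,ab^i .$$
Then $w=u_{L+1}$, and $u_i$ is the prefix of $w$ preceding its $i$-th letter $a$.

The presentation of $\Gamma$ truncated at $a_n$ defines the free group on $a_n,b$. Since $w(a,b)$ and $b$ do not commute, they freely generate a subgroup of $\mathbb F_2$. So each truncation embeds in the next. Thus $\Gamma$ is the increasing union of the groups $\Gamma_n=\langle a_n,b\rangle$, each free on the two displayed generators. Write $u_{n,i}=u_i(a_n,b)$.

### A norm estimate

The following is an estimate of Powers type [Po]. Here $\lambda$ is the left regular representation.

**Lemma 4.** $\big\|\sum_{i=1}^L\lambda(u_i)\big\|\le(1+\sqrt2)\sqrt L<\sqrt{6L}$.

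*Proof.* Put $p_0=1$ and $p_j=u_ja$ for $j\ge1$. Each $p_j$ is a proper prefix of $p_{j+1}$. For a reduced word $y$, let $\delta(y)$ be the largest $j$ such that $y$ begins with $p_j$.

For $1\le i\le L$ and a reduced word $x$, call $(i,x)$ *special* if $x$ begins with $ab^ia$ or with $b^{-(i-1)}a^{-1}$. Each $x$ belongs to at most one special pair.

Suppose $(i,x)$ is not special, and let $y$ be the reduced form of $u_ix$. Then $y$ begins with $p_{i-1}$. Indeed, for $i\ge2$ we have $u_i=p_{i-1}b^{i-1}$, and the last letter of $p_{i-1}$ is not cancelled. Also $y$ does not begin with $p_{i+1}=u_iab^ia$. Hence $i\in\{\delta(y),\delta(y)+1\}$.

The matrix of $\sum_i\lambda(u_i)$ has a 1 in position $(u_ix,x)$ for each pair $(i,x)$. The special pairs contribute at most one entry per column and at most $L$ per row. The other pairs contribute at most $L$ entries per column and at most two per row. By the Schur test, the two parts have norms at most $\sqrt L$ and $\sqrt{2L}$. ∎

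### Finite models

For a finite $\mathbb F_2$-set $V$, let $\pi_V^0$ be the representation $(\pi_V^0(g)\varphi)(v)=\varphi(vg)$ on the functions of mean zero.

Let $\mathbb F_2$ act on a set $V$ of $N$ points by two independent uniformly random permutations. We use two published facts about the limit $N\to\infty$.

* For each $z$ in the group ring, $\|\pi_V^0(z)\|\to\|\lambda(z)\|$ in probability (Bordenave–Collins [BC]).
* For fixed $\ell$, the numbers of cycles of lengths $1,\dots,\ell$ in the Schreier multigraph converge jointly in law to independent Poisson variables (see [DJPP]). In particular, the probability that the girth exceeds $\ell$ has a positive limit.

If the girth exceeds $\ell$, then no nontrivial element of length at most $\ell$ fixes a point. Combining the two facts gives:

> **(M)** Given $\varepsilon>0$, finitely many nontrivial $g\in\mathbb F_2$ and finitely many $z\in\mathbb C\mathbb F_2$, there are arbitrarily large finite $\mathbb F_2$-sets $V$ on which each $g$ has no fixed point and each $z$ satisfies $\|\pi_V^0(z)\|\le\|\lambda(z)\|+\varepsilon$.

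### The lower bound

**Proposition 5.** $\rho_{s_\Gamma}(\{a_1\}\mid\{a_0,b\})\ge1/60$.

*Proof.* Suppose not. Take $A,W,\theta,\xi$ from Lemma 1, with $I(\xi)<1/60$. Since $\theta$ is bounded, changing $\xi$ on a set of small measure changes $I(\xi)$ only slightly. So we may assume that $\xi(x)=\xi_0(x|_J)$ for a finite set $J\subseteq\Gamma$. Choose $M\ge1$ with $W\cup J\subseteq\Gamma_M$.

For $n\le M$, the regular representation of $\Gamma_M$ restricts to a multiple of the regular representation of $\Gamma_n$. So Lemma 4 bounds the norm of $\sum_iu_{n,i}$ in the regular representation of $\Gamma_M$. Apply (M) to $\Gamma_M\cong\mathbb F_2$. We get a finite $\Gamma_M$-set $V$ of size $N\ge60$ such that:

* **(a)** For each $v\in V$, the map $g\mapsto vg$ is injective on $WJ$, and on each set $\{u_{n,i}^{-1}u_{n,k}:1\le i,k\le L\}$ with $1\le n\le M$.
* **(b)** $\big\|\sum_{i=1}^L\pi_V^0(u_{n,i})\big\|^2\le6L$ for $1\le n\le M$.

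Put $K=\lfloor N/60\rfloor$.

**Transfer to $V$.** Label the points of $V$ by independent uniform variables $\omega(v)\in[0,1]$, and set
$$\zeta(v)=\xi_0\big((\omega(vh))_{h\in J}\big).$$
By (a), for each $v$ the pattern $(\zeta(vg))_{g\in W}$ has the same law as $(\xi(xg))_{g\in W}$. So the expectation of $I(\zeta)$ is $I(\xi)$, and some labelling has $I(\zeta)<1/60$. By Lemma 1, there is a set $\Psi\subseteq V\times\Gamma_M$ with
$$|\Psi|\le K,\qquad V\times\{a_1\}\subseteq\big\langle\Psi\cup(V\times\{a_0,b\})\big\rangle .\tag{3}$$

**A presentation.** Let $D$ have letters $z_{n,v}$ and relators
$$R_{n,v}=z_{n-1,v}^{-1}\;z_{n,vu_{n,1}}\,z_{n,vu_{n,2}}\cdots z_{n,vu_{n,L}}\qquad(1\le n\le M,\ v\in V),$$
where the first factor is omitted when $n=1$. We call $n$ the *level* of $z_{n,v}$ and of $R_{n,v}$.

Define a $D$-valued cocycle by
$$c(v,gh)=c(v,g)\,c(vg,h),\qquad c(v,b)=c(v,a_0)=1,\qquad c(v,a_n)=z_{n,v}\quad(1\le n\le M).$$
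Initially $g$ and $h$ lie in the free group on $b,a_0,\dots,a_M$. The relator $R_{n,v}$ says exactly that $c(v,a_{n-1})=c(v,w(a_n,b))$. So $c$ descends to a cocycle $V\times\Gamma_M\to D$.

By (3), the subgroup of $D$ generated by the at most $K$ elements of $c(\Psi)$ contains all $N$ letters $z_{1,v}$. Since $N>2K$, this contradicts Proposition 3 once we verify (R1)–(R3).

**(R1).** Since $u_{n,1}=1$, condition (a) shows that the points $vu_{n,i}$, $1\le i\le L$, are distinct.

**(R2).** Relators whose levels differ by at least 2 share no letter. The relators $R_{n,v}$ and $R_{n+1,v'}$ can share only $z_{n,v'}$.

Suppose that $v\neq v'$ and that $R_{n,v}$ and $R_{n,v'}$ share two letters. Both letters have level $n$, so
$$vu_{n,i}=v'u_{n,i'},\qquad vu_{n,k}=v'u_{n,k'}$$
with $i\ne k$ and $i'\neq k'$. Applying (a) at the point $vu_{n,i}$ gives $u_i^{-1}u_k=u_{i'}^{-1}u_{k'}$.

For $i<k$, the element $u_i^{-1}u_k$ is the positive word $ab^i\cdots ab^{k-1}$. For $i>k$ it is the inverse of such a word. In both cases it determines $(i,k)$. So $i=i'$, and then $v=v'$, a contradiction.

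**(R3).** Fix $n$ and a set $T\subseteq V$ with $0<|T|\le K$. Put $\varphi=\sum_{i=1}^L1_{Tu_{n,i}}$. Split $1_T$ into its constant and mean-zero parts, and apply (b) to the adjoint operator. This gives
$$\sum_v\varphi(v)^2\le\frac{L^2|T|^2}{N}+6L|T|\le L^2|T|\Big(\frac1{60}+\frac6{360}\Big)=\frac{L^2|T|}{30}.$$
Since $\sum_v\varphi(v)=L|T|$, the Cauchy–Schwarz inequality gives $|\operatorname{supp}\varphi|\ge30|T|$. (This is Tanner's standard expansion bound.)

So the relators $R_{n,v}$ with $v\in T$ contain at least $30|T|$ letters of level $n$. Summing over the levels proves (R3). ∎

**Proof of Theorem C(1).** The map $b\mapsto b$, $a_n\mapsto a_{n+1}$ sends $\Gamma_n$ isomorphically onto $\Gamma_{n+1}$ for every $n$. So it is an automorphism of $\Gamma$. Twisting a Bernoulli shift by an automorphism gives an isomorphic action. Proposition 5 therefore yields
$$\rho_{s_\Gamma}(\{a_{n+1}\}\mid\{a_n,b\})\ge1/60\qquad\text{for all }n.$$

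Every finite $F\subseteq\Gamma$ lies in some $\Gamma_n$. The arrows labelled by $F$ are then generated by those labelled by $a_n$ and $b$, so $\rho_{s_\Gamma}(\{a_{n+1}\}\mid F)\ge1/60$. Thus $\tau(s_\Gamma)\ge1/60$, and $C(s_\Gamma)=\infty$ by Lemma 2. ∎

## 5. A treeable action of $\Gamma$

A *treeing* of an equivalence relation is an acyclic Borel graph whose components are the equivalence classes. By Gaboriau's theorem [Ga, Théorème IV.1], the cost of the relation equals half the expected degree of any treeing.

We will use the following elementary fact.

> **(F)** A multigraph is a tree if and only if the multigraph obtained by contracting a given family of disjoint subtrees is a tree.

Let $h:\Gamma\to\mathbb R$ be the homomorphism with $h(b)=0$ and $h(a_n)=L^{-n}$. Put $d_n=(2L)^n$ and
$$X=[0,1]^\Gamma\times\prod_{n\ge1}\mathbb R/d_n\mathbb Z,$$
with the product probability measure $\mu$. Let $g\in\Gamma$ act by the Bernoulli shift on the first factor, and by adding $L^nh(g)$ on the $n$-th circle. Call this action $\beta$. It is free, after discarding an invariant null set.

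**Proposition 6.** *The action $\beta$ is treeable and has cost 2.*

*Proof.* Let $E$ and $E_n$ be the orbit relations of $\Gamma$ and $\Gamma_n$. Write $e_n(x)$ for the edge $\{x,xa_n\}$, and $\mathcal B$ for the set of all edges $\{x,xb\}$. Then $\mathcal B\cup e_n(X)$ is a treeing of $E_n$.

For $n\ge1$, let $t_n(x)\in\{0,\dots,d_n-1\}$ be the integer part of the $n$-th circle coordinate of $x$. Then $t_n(xb)=t_n(x)$ and $t_n(xa_n)\equiv t_n(x)+1\pmod{d_n}$. Put
$$X_n=\{x:t_n(x)\le d_n-L\},\qquad\text{so that}\qquad\mu(X\setminus X_n)\le L/d_n .$$

**Step 1: for $n\ge1$, the graph**
$$\mathcal T_n=\mathcal B\ \cup\ e_{n-1}(X_n)\ \cup\ \{e_n(y):t_n(y)\le L-2\}$$
**is a treeing of $E_n$.**

Start with $\mathcal B\cup e_n(X)$. For $k=d_n-1,d_n-2,\dots,L-1$ in turn, replace every edge $e_n(y)$ with $t_n(y)=k$ by $e_{n-1}(x)$, where $x=yu_{n,L}^{-1}$. Here $t_n(x)=k-L+1$, so the final graph is $\mathcal T_n$.

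Both before and after stage $k$, the graph contains the forest
$$\mathcal H_k=\mathcal B\cup\{e_n(y'):t_n(y')<k\}.$$
The path reading $u_{n,L}$ joins $x$ to $y$ inside $\mathcal H_k$, because its $a_n$-edges start at heights $k-L+1,\dots,k-1$. The point $xa_{n-1}=ya_nb^L$ is joined to $ya_n$ inside $\mathcal B$.

So once the components of $\mathcal H_k$ are contracted, each new edge has the same endpoints as the edge it replaces. By (F), every stage produces a treeing of $E_n$.

**Step 2: a smaller exhaustion of $E$.** For $n\ge0$, let $Y_n$ be the set of $x$ such that
$$x\,u_{n+1,i_1}u_{n+2,i_2}\cdots u_{n+k,i_k}\in X_{n+k+1}$$
for all $k\ge0$ and all $i_1,\dots,i_k\in\{1,\dots,L\}$. Then
$$Y_n\subseteq X_{n+1},\qquad Y_nu_{n+1,i}\subseteq Y_{n+1}\quad(1\le i\le L),\tag{4}$$
and
$$\mu(X\setminus Y_n)\le\sum_{k\ge0}\frac{L^{k+1}}{(2L)^{n+k+1}}=(2L)^{-n}.\tag{5}$$

Let $\mathcal S_n=\mathcal B\cup e_n(Y_n)$. This is a treeing of a subrelation $P_n\subseteq E_n$. By (4), we have $\mathcal S_n\subseteq\mathcal T_{n+1}$ and $P_n\subseteq P_{n+1}$.

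For $k\le n$, the element $a_k$ is a positive word in $a_n,b$ with $L^{n-k}$ occurrences of $a_n$. By (5),
$$\mu\{x:(x,xa_k)\notin P_n\}\le L^{n-k}(2L)^{-n}\le2^{-n}.$$
Hence $\bigcup_nP_n=E$ almost everywhere.

**Step 3: $P_{n+1}$ has a treeing containing $\mathcal S_n$.** This is Conley's lemma [TD, Lemma 6.9], which rests on a construction of Jackson–Kechris–Louveau. We recall the argument.

A $P_{n+1}$-class $O$ lies in one component of $\mathcal T_{n+1}$, and this component is a locally finite tree. Send each vertex of the tree to its nearest point of $O$, breaking ties by a fixed Borel linear order on $X$. If a vertex is sent to $o$, then so is every vertex on its geodesic to $o$. So the fibres are subtrees, each containing exactly one point of $O$.

Contracting the fibres gives a tree on $O$ that contains every edge of $\mathcal T_{n+1}$ with both ends in $O$. The construction is Borel. We obtain a treeing of $P_{n+1}$ of the form $\mathcal S_n\sqcup\mathcal U_n$.

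**Step 4: the union.** Put $\mathcal F_0=\mathcal S_0$ and $\mathcal F_{n+1}=\mathcal F_n\cup\mathcal U_n$. Suppose inductively that $\mathcal F_n$ is a treeing of $P_n$. Contracting the components of $\mathcal F_n$ in $\mathcal F_{n+1}$ gives the same multigraph as contracting the components of $\mathcal S_n$ in $\mathcal S_n\cup\mathcal U_n$. By (F), $\mathcal F_{n+1}$ is a treeing of $P_{n+1}$.

The increasing union $\bigcup_n\mathcal F_n$ is therefore a treeing of $E$. By Gaboriau's theorem and monotone convergence,
$$C(E)=\lim_nC(P_n)=\lim_n\big(1+\mu(Y_n)\big)=2.\qquad∎$$

**Proof of Theorem C(2)–(4).** Let $\alpha$ be any free action of $\Gamma$. Its orbit relation is the increasing union of the orbit relations of the groups $\Gamma_n$, each of cost 2. So $PC(\alpha)\le2$.

The treeing of $\beta$ lifts to a treeing of $\alpha\times\beta$ with the same expected degree. Since $\alpha\prec\alpha\times\beta$, (T1) and (T2) give
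$$PC(\alpha)\ge PC(\alpha\times\beta)=C(\alpha\times\beta)=2.$$
This proves part 3.

By part 3 and (T2), every free treeable action of $\Gamma$ has cost 2. Since $C(s_\Gamma)=\infty$, part 4 follows.

Finally, almost every ergodic component of $\beta$ is free and treeable, and hence has cost 2. By Hjorth's theorem [Hj], an ergodic treeable relation of cost 2 is generated by a free action of $\mathbb F_2$. This proves part 2. ∎

**Remark.** The implication $PC(E)=1\Rightarrow C(E)=1$ in (T2), which goes back to Gaboriau, is sharp. By the induction formula [Ga], taking the product with the complete relation on $k$ points changes a cost $c$ into $1+(c-1)/k$. Apply this to the orbit relations of the groups $\Gamma_n$ and $\Gamma$ in $s_\Gamma$. For every $k$, we get an increasing sequence of relations of cost $1+1/k$ whose union has infinite cost.

## References

[AW] M. Abért, B. Weiss, *Bernoulli actions are weakly contained in any free action*, Ergodic Theory Dynam. Systems 33 (2013), 323–333.

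[AO] G. Arzhantseva, A. Ol'shanskii, *The class of groups all of whose subgroups with lesser number of generators are free is generic*, Math. Notes 59 (1996).

[BDL] U. Bader, B. Duchesne, J. Lécureux, *Amenable invariant random subgroups*, Israel J. Math. 213 (2016).

[BC] C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).

[BKKO] E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, *C\*-simplicity and the unique trace property for discrete groups*, Publ. Math. IHÉS 126 (2017).

[BGV] B. Bursics, J. Grebík, Z. Vidnyánszky, *A counterexample to the subgraphings approximate the cost problem*, arXiv:2611.20262.

[BK] P. Burton, A. Kechris, *Weak containment of measure preserving group actions*, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1611.07921.

[DS] M. Donoso-Echenique, E. Silva, *The first ℓ²-Betti number, cost and rank gradient of few-relator random groups*, arXiv:2610.29502.

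[DJPP] I. Dumitriu, T. Johnson, S. Pal, E. Paquette, *Functional limit theorems for random regular graphs*, Probab. Theory Related Fields 156 (2013).

[Ga] D. Gaboriau, *Coût des relations d'équivalence et des groupes*, Invent. Math. 139 (2000).

[Hj] G. Hjorth, *A lemma for cost attained*, Ann. Pure Appl. Logic 143 (2006).

[Ke] A. Kechris, *Global aspects of ergodic group actions*, Math. Surveys Monogr. 160, AMS, 2010.

[LS] R. Lyndon, P. Schupp, *Combinatorial group theory*, Springer, 1977.

[MW] J. McCammond, D. Wise, *Coherence, local quasiconvexity, and the perimeter of 2-complexes*, Geom. Funct. Anal. 15 (2005).

[OAI] OpenAI, *A group without fixed price*, OpenAI Math Release preprint, October 5, 2026.

[PW] A. Poulin, K. Wróbel, *Cost of one-relator groups*, arXiv:2606.23506.

[Po] R. Powers, *Simplicity of the C\*-algebra associated with the free group on two generators*, Duke Math. J. 42 (1975).

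[St] J. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).

[TD] R. Tucker-Drob, *Shift-minimal groups, fixed price 1, and the unique trace property*, arXiv:1211.6395.
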